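\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,fullpage,booktabs}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\disc}{disc}
\newcommand{\dmax}{d_{\max}}
\renewcommand{\theenumi}{\alph{enumi}}

\begin{document}

\title{Weighted carpooling and divisibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that each job in a sequence of weighted jobs is shared fractionally
among several machines. The weighted carpooling conjecture, stated by Liu and
Reis, asserts that each job can be given to one of the machines sharing it so
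that, at all times, the load of every machine is within one maximum job weight
of its fractional load. We disprove this conjecture. There are instances with
weights $7$ and $9$, and with at most two machines per job, in which the
unavoidable error comes arbitrarily close to $10/9$ times the maximum weight.
We also determine exactly which sets of weights satisfy the conjecture: they
are the sets that are totally ordered by divisibility. The same classification
follows for the two-sided conjecture of Morell and Skutella on single-source
unsplittable flows. This gives a converse to their theorem on divisible
demands.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

This article answers a question about rounding a fractional assignment of jobs
to machines while keeping every partial sum close to its original value. When
all jobs have the same weight, an error of one job weight suffices. It has been
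conjectured that the same bound holds for arbitrary weights. We show that the
bound fails as soon as we allow two weights, neither of which is an integer
multiple of the other.

We set up the rounding problem in \S\ref{subsec:model}. In
\S\ref{subsec:conj} we state the conjecture and refute it with an example that
can be checked by hand. Section~\ref{subsec:lower} gives our general lower
bound, and \S\ref{subsec:flows} gives the classification of weight sets, both
for assignments and for unsplittable flows. Earlier work is reviewed in
\S\ref{subsec:related}.

\subsection{Rounding Fractional Assignments}
\label{subsec:model}

Write $[n]=\{1,2,\ldots,n\}$. An \emph{instance} consists of a set $[m]$ of
\emph{machines}, a sequence $1,2,\ldots,n$ of \emph{jobs} with positive real
\emph{weights} $d_1,\ldots,d_n$, and a matrix $x\in[0,1]^{m\times n}$ whose
columns each sum to $1$. Let $\dmax=\max_j d_j$. We call $d_jx_{ij}$ the
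\emph{share} of machine $i$ in job $j$, so the shares in a job add up to its
weight. Machine $i$ is \emph{eligible} for job $j$ if $x_{ij}>0$. The instance
is \emph{$2$-sparse} if every job has at most two eligible machines.

A \emph{rounding} is a function $\sigma:[n]\rightarrow[m]$ that sends each job
to an eligible machine. For $t\in[n]$, the \emph{fractional load} of machine
$i$ after job $t$ is the sum of its shares in jobs $1,\ldots,t$. Its
\emph{actual load} is the total weight of those jobs among $1,\ldots,t$ that
$\sigma$ sends to $i$. The \emph{error} is the difference
\[
 \err_i(t)=\sum_{j\leq t,\ \sigma(j)=i} d_j\;-\;\sum_{j\leq t} d_jx_{ij},
\]
and the \emph{discrepancy} of $\sigma$ is
$\disc(\sigma)=\max_{i,t}|\err_i(t)|$.

\begin{remark}\label{rem:step}
Suppose the only eligible machines for a job are $i$ and $i'$. If the job is
sent to $i$, then the error of $i$ increases by the weight of the job minus the
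share of $i$. This amount is the share of the \emph{other} machine $i'$.
\end{remark}

\subsection{The Weighted Carpooling Conjecture}
\label{subsec:conj}

If all weights equal $1$, then some rounding has discrepancy less than
$1$~\cite{tijdeman73}. One may think of the jobs as trips, of the eligible
machines as the people in the car, and of $\sigma$ as a fair choice of drivers.
For trips of different lengths, Liu and Reis state the following conjecture.

\begin{conj}[{\cite[Conj.~2]{liu-reis}}]\label{conj:carpool}
Every instance has a rounding $\sigma$ with $\disc(\sigma)\leq\dmax$.
\end{conj}

\begin{example}\label{ex:small}
Take five machines $A,B,C,H,Z$ and six jobs $\ell,g,h,q,z,p$, in this order.
Each job is shared between $A$ and one other machine, as follows.
\begin{center}
\begin{tabular}{lcccccc}\toprule
job & $\ell$ & $g$ & $h$ & $q$ & $z$ & $p$\\\midrule
weight & 9 & 12 & 12 & 12 & 12 & 12\\
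share of $A$ & 4 & 4 & 5 & 9 & 1 & 9\\
other machine & $B$ & $C$ & $H$ & $B$ & $Z$ & $C$\\
share of other machine & 5 & 8 & 7 & 3 & 11 & 3\\\bottomrule
\end{tabular}
\end{center}
We claim that a rounding of discrepancy at most $12$ must send $z$ to $Z$.
Suppose instead that it sends $z$ to $A$.
\begin{itemize}
\item Say $\ell$ goes to $B$. Then $q$ goes to $A$, since otherwise the error
 of $B$ reaches $4+9=13$. After job $h$, machine $A$ has fractional load $13$,
 and its actual load is a multiple of $12$. The actual load cannot be $0$, so
 $\err_A(h)\geq-1$. Hence $\err_A(z)\geq-1+3+11=13$.
\item Say $\ell$ goes to $A$. Then $g$ goes to $C$, since otherwise the error
 of $A$ reaches $5+8=13$. Next, $p$ goes to $A$, since otherwise the error of
 $C$ reaches $4+9=13$. After job $q$, machine $A$ has fractional load $22$, and
 its actual load is $9$ more than a multiple of $12$. The actual load cannot be
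 $9$, so $\err_A(q)\geq-1$. Hence $\err_A(p)\geq-1+11+3=13$.
\end{itemize}
Both cases are impossible, so $z$ goes to $Z$ and raises the error of $Z$
by $1$.

Now concatenate $13$ copies of these six jobs. Use new machines $A,B,C$ for
each copy, but the same $H$ and $Z$ throughout. A rounding of discrepancy at
most $12$ would leave $Z$ with error $13$, which is absurd. This instance, with
$41$ machines and $78$ jobs, is therefore a counterexample to
Conjecture~\ref{conj:carpool}.
\end{example}

\subsection{Lower Bounds for Two Weights}
\label{subsec:lower}

Our main result extends Example~\ref{ex:small} to every pair of weights in
which the smaller does not divide the larger. After scaling, we may take the
weights to be $d$ and $1$, where $0<d<1$ and $1/d$ is not an integer. Let
$k=\lfloor 1/d\rfloor$, so that $kd<1<(k+1)d$. Define the positive number
\begin{equation}\label{eq:eta}
 \eta(d)=\min\left\{\frac{1-kd}{2k},\ \frac{(k+1)d-1}{2k+3}\right\}.
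\end{equation}

\begin{theorem}\label{thm:lower}
Suppose $0<d<1$ and $1/d$ is not an integer. For each $\delta$ with
$0<\delta<\eta(d)$, there is a $2$-sparse instance whose set of weights is
$\{d,1\}$ and in which every rounding has discrepancy at least
$1+\eta(d)-\delta$.
\end{theorem}

We construct these instances in \S\ref{sec:gadget} and prove the theorem in
\S\ref{sec:analysis}. For $7/9\leq d<1$ we have $\eta(d)=(1-d)/2$. Thus the
conjecture fails even when the two weights are arbitrarily close together.
Taking $d=7/9$ gives the next statement.

\begin{cor}\label{cor:ten-ninths}
For every $c<10/9$, there is a $2$-sparse instance with weights $7$ and $9$ in
which every rounding has discrepancy greater than $c\cdot\dmax$.
\end{cor}

\subsection{Unsplittable Flows and Divisibility Chains}
\label{subsec:flows}

Conjecture~\ref{conj:carpool} is a special case of a conjecture about networks.
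Consider an acyclic digraph with a source $s$ and terminals
$\tau_1,\ldots,\tau_n$ having positive \emph{demands} $d_1,\ldots,d_n$. A
\emph{flow} is a nonnegative function on the arcs whose net inflow is $d_j$ at
each $\tau_j$ and zero at every other vertex except $s$. A flow is
\emph{unsplittable} if it is obtained by sending each demand $d_j$ along a
single path from $s$ to $\tau_j$.

\begin{conj}[Morell and Skutella~\cite{morell-skutella}]\label{conj:flow}
For every flow $f$, there is an unsplittable flow $f'$ with
$|f'(a)-f(a)|\leq\dmax$ for all arcs $a$.
\end{conj}

Call a set $W$ of positive real numbers a \emph{divisibility chain} if $w'/w$
is an integer whenever $w\leq w'$ belong to $W$. Morell and Skutella proved
their conjecture when the demands form a divisibility chain. In
\S\ref{sec:classify} we show that their hypothesis cannot be weakened for any
set of demands, even in the setting of Conjecture~\ref{conj:carpool}.

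\begin{theorem}\label{thm:classify}
For a set $W$ of positive real numbers, the following are equivalent.
\begin{enumerate}
\item $W$ is a divisibility chain.\label{cl:chain}
\item Conjecture~\ref{conj:flow} holds for all flows with demands in
 $W$.\label{cl:flow}
\item Conjecture~\ref{conj:carpool} holds for all instances with weights in
 $W$.\label{cl:carpool}
\item Conjecture~\ref{conj:carpool} holds for all $2$-sparse instances with
 weights in $W$.\label{cl:sparse}
\end{enumerate}
\end{theorem}

\subsection{Related Prior Work}
\label{subsec:related}

First, we discuss assignments. With unit weights and no eligibility
requirement, the rounding problem is the chairman assignment problem; see
Tijdeman~\cite{tijdeman73,tijdeman80}. The carpooling interpretation is due to
Fagin and Williams~\cite{fagin-williams}; see also~\cite{ajtai}. The work
closest to ours is that of Liu and Reis~\cite{liu-reis}. They prove that, for
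arbitrary weights, the discrepancy can be made less than $\dmax$ if jobs may be
sent to ineligible machines. Our examples show that this freedom is essential.
They also show that the constant $1$ in Conjecture~\ref{conj:carpool} cannot be
replaced by anything smaller. To our knowledge, no lower bound above $1$ was
known for this problem. Weighted carpooling and its generalizations to matroids
are discussed further by B\'erczi, Liu, Reis, and Tarnawski~\cite{blrt}.

Much of the interest in the problem comes from scheduling. An efficient form of
Conjecture~\ref{conj:carpool} would have given a $3$-approximation for maximum
flow time with restricted assignment~\cite{morell-skutella,liu-reis}. Bansal,
Rohwedder, and Svensson~\cite{brs} relate flow time to prefix discrepancy, and
their work yields roundings of discrepancy $O(\sqrt{\log n})\cdot\dmax$. Our
results concern the exact bound $\dmax$. They are compatible with a bound
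$c\cdot\dmax$ for a larger absolute constant $c$, and we prove no such upper
bound here.

Second, we discuss flows. Each half of Conjecture~\ref{conj:flow} is true by
itself. Dinitz, Garg, and Goemans~\cite{dgg} proved that one can achieve
$f'\leq f+\dmax$, and Morell and Skutella~\cite{morell-skutella} proved that
one can achieve $f'\geq f-\dmax$. Both bounds can be achieved together in
planar digraphs~\cite{tvz} and in series-parallel digraphs~\cite{msw}. For
general acyclic digraphs, a two-sided error of $O(\log n)\cdot\dmax$ is
obtained in~\cite{general-digraphs}. The use of divisible demands goes back at
least to Skutella~\cite{skutella}.

Goemans conjectured that the bound of~\cite{dgg} can be achieved without
increasing a given linear cost. That conjecture was refuted in 2026;
see~\cite{anatomy,afrasyab}. Its failure does not decide
Conjecture~\ref{conj:carpool} or Conjecture~\ref{conj:flow}, which involve no
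costs. Indeed, Goemans's conjecture fails for planar
digraphs~\cite{afrasyab}, where Conjecture~\ref{conj:flow} holds.

\section{A Gadget for Two Weights}
\label{sec:gadget}

Throughout this section and the next, fix $d$ and $\delta$ as in
Theorem~\ref{thm:lower}. Write $k=\lfloor1/d\rfloor$ and $\eta=\eta(d)$. We
build a \emph{gadget} that forces a certain machine $Z$ to receive slightly
more than its fractional load.

The gadget has one job of weight $d$, shared between machines $A$ and $B$. The
placement of this job has two effects. It creates a positive error on the
machine that receives it, which eventually pushes another job onto $A$. It also
fixes the actual load of $A$ modulo $1$ for all later times. We choose the
shares so that, for either placement, the two effects together push a job from
$A$ onto $Z$.

\subsection{Definition of the Gadget}
\label{subsec:def-gadget}

Set
\[ \beta=1+\eta-kd \qquad\text{and}\qquad \alpha=d-\beta=(k+1)d-1-\eta. \]
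The two terms in the minimum~\eqref{eq:eta} give the inequalities
\begin{align}
 1/k-d&\geq 2\eta,\label{eq:first}\\
 \alpha&\geq(2k+2)\eta.\label{eq:second}
\end{align}
The gadget uses five machines $A,B,C,H,Z$. It has $4k+2$ jobs, which appear in
the order
\[ \ell,\ g,\quad h_1,q_1,z_1,p_1,\quad h_2,q_2,z_2,p_2,\quad\ldots,\quad
   h_k,q_k,z_k,p_k. \]
Table~\ref{tab:gadget} lists the weights and shares. The numbers
$\varphi_1,\ldots,\varphi_k$ are chosen one at a time: $\varphi_r$ is the
unique number in $[0,1)$ for which
\begin{equation}\label{eq:phase}
 \text{the fractional load of $A$ after job $h_r$ is congruent to $\eta$
 modulo $1$.}
\end{equation}
We call $A$, $B$, and $C$ the \emph{private machines} of the gadget. When a
gadget is part of a larger instance, its jobs are consecutive, and its private
machines are eligible for no other jobs.

\begin{table}[ht]
\begin{tabular}{ccccc}\toprule
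job & weight & share of $A$ & other machine & share of other machine\\\midrule
$\ell$ & $d$ & $\beta$        & $B$ & $\alpha$\\
$g$    & $1$ & $(2k+1)\eta$   & $C$ & $1-(2k+1)\eta$\\
$h_r$  & $1$ & $\varphi_r$    & $H$ & $1-\varphi_r$\\
$q_r$  & $1$ & $d$            & $B$ & $1-d$\\
$z_r$  & $1$ & $1-1/k+\delta$ & $Z$ & $1/k-\delta$\\
$p_r$  & $1$ & $1/k-2\eta$    & $C$ & $1-1/k+2\eta$\\\bottomrule
\end{tabular}
\medskip
\caption{The jobs of the gadget, where $r\in[k]$. Machines not listed in a row
have share zero in that job.}
\label{tab:gadget}
\end{table}

\begin{lemma}\label{lem:valid}
Table~\ref{tab:gadget} defines a $2$-sparse instance.
\end{lemma}
\begin{proof}
In each row the two shares sum to the weight, so we need only check that they
are nonnegative. We have $\beta>0$ because $kd<1$, and $\alpha>0$
by~\eqref{eq:second}. It follows that $0<(2k+1)\eta<\alpha<d<1$. This handles
the jobs $\ell$, $g$, and $q_r$, while $h_r$ is handled by the choice
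$\varphi_r\in[0,1)$. Finally,~\eqref{eq:first} gives
$0<\delta<2\eta<1/k\leq1$, which handles $z_r$ and $p_r$.
\end{proof}

\begin{example}\label{ex:seven-nine}
Let $d=7/9$, so that $k=1$ and $\eta=1/9$. Multiplying all weights and shares
by $9$ and writing $\epsilon=9\delta$, we get the following gadget.
\begin{center}
\begin{tabular}{lcccccc}\toprule
job & $\ell$ & $g$ & $h_1$ & $q_1$ & $z_1$ & $p_1$\\\midrule
weight & 7 & 9 & 9 & 9 & 9 & 9\\
share of $A$ & 3 & 3 & 4 & 7 & $\epsilon$ & 7\\
other machine & $B$ & $C$ & $H$ & $B$ & $Z$ & $C$\\
share of other machine & 4 & 6 & 5 & 2 & $9-\epsilon$ & 2\\\bottomrule
\end{tabular}
\end{center}
Arguing as in Example~\ref{ex:small}, one finds that sending $z_1$ to $A$
produces an error of absolute value at least $10-\epsilon$ on a private
machine.
\end{example}

\subsection{Errors Modulo \texorpdfstring{$1$}{1}}
\label{subsec:mod-one}

Call a rounding \emph{tame} on the gadget if, at all times, the errors of the
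three private machines have absolute value less than $1+\eta-\delta$. No
condition is placed on $H$ or $Z$. The next lemma shows that at certain times,
which depend on the placement of $\ell$, tameness implies a much stronger lower
bound on the error of $A$.

\begin{lemma}\label{lem:mod-one}
Let $\sigma$ be tame, and let $r\in[k]$.
\begin{enumerate}
\item If $\sigma(\ell)=B$, then $\err_A(h_r)\geq-\eta$.\label{mod:B}
\item If $\sigma(\ell)=A$, then $\err_A(q_r)\geq-\eta$.\label{mod:A}
\end{enumerate}
\end{lemma}
\begin{proof}
Every job of the gadget other than $\ell$ has weight $1$. If $\sigma(\ell)=B$,
then the actual load of $A$ is always an integer. By~\eqref{eq:phase},
$\err_A(h_r)\equiv-\eta\pmod 1$. If $\sigma(\ell)=A$, then the actual load of
$A$ is congruent to $d$ from job $\ell$ onward. The fractional load of $A$
after job $q_r$ is congruent to $\eta+d$, so
$\err_A(q_r)\equiv-\eta\pmod 1$. In either case, the error in question is
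congruent to $-\eta$, and it exceeds $-1-\eta$ by tameness. So it is at least
$-\eta$.
\end{proof}

\section{Analysis of Tame Roundings}
\label{sec:analysis}

This section proves Theorem~\ref{thm:lower}. The key fact is the following
property of the gadget.

\begin{prop}\label{prop:export}
Every tame rounding sends at least one of $z_1,\ldots,z_k$ to $Z$.
\end{prop}

In \S\ref{subsec:forced} we show that $A$ must receive one of the jobs $q_r$ or
one of the jobs $p_r$, according to the placement of $\ell$. In
\S\ref{subsec:export} we show that $A$ then has no room for the adjacent job
$z_r$. We combine many copies of the gadget in \S\ref{subsec:proof-lower}. All
computations of errors use Remark~\ref{rem:step} and Table~\ref{tab:gadget}.

\subsection{Jobs Forced onto \texorpdfstring{$A$}{A}}
\label{subsec:forced}

\begin{lemma}\label{lem:forced}
Let $\sigma$ be tame.
\begin{enumerate}
\item If $\sigma(\ell)=B$, then $\sigma(q_r)=A$ for some
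 $r\in[k]$.\label{forced:B}
\item If $\sigma(\ell)=A$, then $\sigma(p_r)=A$ for some
 $r\in[k]$.\label{forced:A}
\end{enumerate}
\end{lemma}
\begin{proof}
Machine $B$ is eligible only for $\ell,q_1,\ldots,q_k$. If it received all of
these jobs, we would have
\[ \err_B(q_k)=\beta+kd=1+\eta, \]
contrary to tameness. This proves~(\ref{forced:B}).

For~(\ref{forced:A}), assume $\sigma(\ell)=A$. If $\sigma(g)=A$ as well,
then~\eqref{eq:second} gives
\[ \err_A(g)=\alpha+1-(2k+1)\eta\geq1+\eta. \]
So $\sigma(g)=C$. Machine $C$ is eligible only for $g,p_1,\ldots,p_k$. If it
received all of these jobs, we would have
\[ \err_C(p_k)=(2k+1)\eta+k(1/k-2\eta)=1+\eta. \]
Hence some $p_r$ goes to $A$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:export}}
\label{subsec:export}

Let $\sigma$ be tame, and suppose that $\sigma(z_r)=A$ for every $r\in[k]$.

If $\sigma(\ell)=B$, use Lemma~\ref{lem:forced}(\ref{forced:B}) to choose $r$
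with $\sigma(q_r)=A$. The two jobs following $h_r$ are $q_r$ and $z_r$, and
both go to $A$. By Lemma~\ref{lem:mod-one}(\ref{mod:B}) and~\eqref{eq:first},
\[ \err_A(z_r)=\err_A(h_r)+(1-d)+(1/k-\delta)
   \geq-\eta+1+2\eta-\delta=1+\eta-\delta. \]

If $\sigma(\ell)=A$, use Lemma~\ref{lem:forced}(\ref{forced:A}) to choose $r$
with $\sigma(p_r)=A$. The two jobs following $q_r$ are $z_r$ and $p_r$, and
both go to $A$. By Lemma~\ref{lem:mod-one}(\ref{mod:A}),
\[ \err_A(p_r)=\err_A(q_r)+(1/k-\delta)+(1-1/k+2\eta)\geq1+\eta-\delta. \]

In both cases we have contradicted tameness. \qed

\subsection{Proof of Theorem~\ref{thm:lower}}
\label{subsec:proof-lower}

Choose an integer $N\geq(1+\eta)/(k\delta)$, and concatenate $N$ copies of the
gadget. Each copy has its own private machines, and all copies use the same
machines $H$ and $Z$. By Lemma~\ref{lem:valid}, the result is a $2$-sparse
instance whose set of weights is $\{d,1\}$.

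Suppose some rounding has discrepancy less than $1+\eta-\delta$. Then it is
tame on every copy. By Proposition~\ref{prop:export}, each copy adds at least
$1$ to the actual load of $Z$. Each copy adds exactly
$k(1/k-\delta)=1-k\delta$ to the fractional load of $Z$. So the final error of
$Z$ is at least $Nk\delta\geq1+\eta$, a contradiction. \qed

\medskip
To deduce Corollary~\ref{cor:ten-ninths}, take $d=7/9$, choose $\delta$ with
$0<\delta<\min\{1/9,\,10/9-c\}$, and multiply all weights by $9$.

\begin{remark}
Since $N$ may be as large as we like, the proof gives slightly more. If the
errors of the private machines are held below $1+\eta-\delta$ in absolute
value, then the error of the single machine $Z$ cannot be bounded by any
constant.
\end{remark}

\begin{remark}
For fixed $k$, the first term in~\eqref{eq:eta} decreases with $d$ and the
second increases. They agree when $kd=(4k+3)/(4k+5)$, where their common value
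is $1/(k(4k+5))$. So $10/9$ is the best constant that Theorem~\ref{thm:lower}
provides. We do not claim that it is the optimal constant for weighted
carpooling.
\end{remark}

\section{Classification of Weight Sets}
\label{sec:classify}

We now prove Theorem~\ref{thm:classify}. Besides Theorem~\ref{thm:lower}, we
need two known facts. The first is the divisible case of
Conjecture~\ref{conj:flow}.

\begin{theorem}[Morell and Skutella~\cite{morell-skutella}]\label{thm:ms}
Let $f$ be a flow in an acyclic digraph with a single source, and suppose the
demands form a divisibility chain. Then there is an unsplittable flow $f'$ with
$|f'(a)-f(a)|\leq\dmax$ for all arcs $a$.
\end{theorem}

The second is the encoding of assignments by flows described
in~\cite[\S2]{liu-reis}. We include the short proof.

\begin{lemma}\label{lem:network}
For each instance, there is an acyclic digraph with a flow $f$, whose demands
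are the weights of the instance, with the following property. Roundings
$\sigma$ correspond to unsplittable flows $f'$ in such a way that
$\disc(\sigma)\leq\max_a|f'(a)-f(a)|$.
\end{lemma}
\begin{proof}
Take a source $s$, terminals $\tau_1,\ldots,\tau_n$, and vertices $(i,t)$ for
$i\in[m]$ and $t\in[n]$. For each machine $i$, include the directed path
\[ s\rightarrow(i,n)\rightarrow(i,n-1)\rightarrow\cdots\rightarrow(i,1). \]
Also include an arc $(i,j)\rightarrow\tau_j$ whenever $i$ is eligible for $j$.
This digraph is acyclic. Let $f$ have the value $d_jx_{ij}$ on the arc
$(i,j)\rightarrow\tau_j$, and the value $\sum_{j\leq t}d_jx_{ij}$ on the unique
arc entering $(i,t)$. Then $f$ is a flow with demand $d_j$ at $\tau_j$.

There is exactly one path from $s$ to $\tau_j$ for each machine eligible for
$j$. So choosing one path for each terminal is the same as choosing a rounding
$\sigma$. The path to $\tau_j$ enters $(i,t)$ if and only if $\sigma(j)=i$ and
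$j\leq t$. Hence $f'(a)-f(a)=\err_i(t)$ when $a$ is the arc entering $(i,t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classify}]
Theorem~\ref{thm:ms} shows that~(\ref{cl:chain}) implies~(\ref{cl:flow}), and
Lemma~\ref{lem:network} shows that~(\ref{cl:flow}) implies~(\ref{cl:carpool}).
Statement~(\ref{cl:sparse}) is a special case of~(\ref{cl:carpool}).

Finally, suppose~(\ref{cl:chain}) fails. Choose $w<w'$ in $W$ such that $w'/w$
is not an integer. Apply Theorem~\ref{thm:lower} with $d=w/w'$ and
$\delta=\eta(d)/2$, and multiply all weights by $w'$. We obtain a $2$-sparse
instance with weights $w$ and $w'$ in which every rounding has discrepancy at
least $(1+\eta(d)/2)\,w'>\dmax$. So~(\ref{cl:sparse}) fails.
\end{proof}

\end{document}
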